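\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\bbz}{\mathbb Z}
\newcommand{\bbr}{\mathbb R}
\newcommand{\bbc}{\mathbb C}
\newcommand{\bbf}{\mathbb F}
\newcommand{\cald}{\mathcal D}
\newcommand{\Diff}{\mathfrak{Diff}}
\newcommand{\Con}{\mathfrak{Con}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\tX}{\widetilde X}

\title{Free Contact Actions of Finite Groups\\ and the Jordan Property for Products of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first show that all finite groups acting effectively on a given closed manifold act freely on a single highly connected closed contact manifold. We then turn to the Heisenberg groups of order $p^3$. We prove that all of them act freely on one simply connected product of spheres, preserving one contact structure, and also on one simply connected compact Lie group. In particular, the diffeomorphism group of a simply connected closed manifold need not be Jordan. This settles the simply connected case of a question of Ghys.
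\end{abstract}

\section{Introduction}

A group is called {\it Jordan} if there is a constant $C$ such that each of its finite subgroups has an Abelian subgroup of index at most $C$. Ghys asked whether the diffeomorphism group $\Diff(M)$ of a closed manifold is always Jordan. The answer is yes in dimensions at most three, for homology spheres, and for manifolds of nonzero Euler characteristic; see \cite{Mu19} and the survey \cite{Mu23}. In general it is no. Building on an example of Zarhin \cite{Za14}, Csik\'os, Pyber and Szab\'o \cite{CPS14} showed that $\Diff(T^2\times S^2)$ is not Jordan. Further counterexamples were given by Mundet i Riera \cite{Mu17} and by D.~Szab\'o \cite{Sz23}, and it is now known that the answer becomes yes if `Abelian' is weakened to `nilpotent' \cite{CPS22}.

All of these counterexamples have a torus as a factor, and the construction depends on it. Mundet i Riera \cite[Section 1.3]{Mu18} recorded as an open problem whether a {\it simply connected} closed manifold can have a diffeomorphism group that is not Jordan. We know of no later work that answers this. The known results pointed towards a negative answer. Simply connected closed $4$-manifolds have positive Euler characteristic, so their diffeomorphism groups are Jordan. In every dimension, the symplectomorphism group of a simply connected closed symplectic manifold is Jordan \cite[Theorem 1.3]{Mu18}.

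Our construction has a parallel in the method that Boyer \cite{Bo11}, following Karshon \cite{Ka03} and Lerman \cite{Le03}, uses to look for non-conjugate tori in a contactomorphism group. One takes ruled surfaces of varying degree, each with its own symmetries. One passes to circle bundles over them and recognizes the total spaces as a single manifold, which then carries all the symmetries at once. An analogous construction with ruled surfaces over a torus gives the finite group actions of \cite{CPS14, Mu17} on $T^2\times S^3$, and our task is to get rid of the torus. To do so we keep only the equivariant Euler classes of these actions, encoded in a chain complex. A tensor power of this complex still detects the freeness of the action, but has nothing left in degree one. We realize it by a tower of sphere bundles, and then identify the resulting contact manifolds with one another.

Several of the tools are classical. Killing cohomology classes one at a time to obtain free actions on products of spheres goes back to Benson and Carlson \cite{BC87} and to Adem and Smith \cite{AS01}; there the dimensions of the spheres depend on the group. The idea that for large primes a bounded range of degrees behaves as in rational homotopy theory was used for Abelian groups by Hanke \cite{Ha09}. The passage from complexes to manifolds is the theory of thickenings of Mazur and Wall \cite{Ma63, Wa66b}. Our main result is the following.

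\begin{theorem}\label{spheres}
For every integer $k\geq 2$ there are a product $M$ of spheres, each of dimension at least $2k-1$, and a Stein fillable contact structure $\cald$ on $M$, such that for every prime $p$ the group $H_p$ acts freely on $(M,\cald)$ by contactomorphisms. Consequently neither $\Diff(M)$ nor the contactomorphism group $\Con(M,\cald)$ is Jordan. If finitely many primes are excluded, then for $k=2$ one can take
\[
M=(S^3)^5\times (S^5)^4\times S^7\times S^{79}.
\]
\end{theorem}

Here $H_p$ is the Heisenberg group of upper triangular unipotent $3\times 3$ matrices over $\bbf_p$. It is a non-Abelian group of order $p^3$, so its Abelian subgroups have index at least $p$. The same method applies to Lie groups.

\begin{theorem}\label{lie}
There is a product of special unitary groups on which $H_p$ acts smoothly and freely for every prime $p$.
\end{theorem}

If one does not ask for a manifold of a prescribed form, there is a more general statement with a shorter proof.

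\begin{theorem}\label{universal}
Let $N$ be a closed connected manifold and let $k\geq 1$. There is a closed $k$-connected Stein fillable contact manifold on which every finite subgroup of $\Diff(N)$ acts freely by contactomorphisms.
\end{theorem}

For example, by \cite[Theorem B]{Sz23} and Theorem \ref{universal}, all finite nilpotent groups of class at most two and rank at most $r$ act freely on a single $k$-connected closed manifold.

\section{A brief review of the tools}

This section fixes notation and states the results that we quote. Cohomology has integer coefficients unless others are shown.

\subsection{Heisenberg groups and Boothby--Wang bundles}\label{heis}

Let $\mathcal H$ be $\bbr^3$ with the product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$. Let $\Gamma=\bbz^3$ and $\Gamma_p=(p\bbz)^3$. Then $\Gamma_p$ is normal in $\Gamma$ and $G=\Gamma/\Gamma_p$ is the group $H_p$. It is generated by the elements $a=(1,0,0)$ and $b=(0,1,0)$, both of order $p$. Its center $Z$ is generated by $(0,0,1)$, and $A=G/Z$ is isomorphic to $(\bbz/p)^2$.

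The left invariant contact form $dz-x\,dy$ makes $\Gamma_p\backslash\mathcal H$ a Boothby--Wang circle bundle over the torus $T=\bbr^2/p\bbz^2$, with Euler number $\pm p$. Let $L\to T$ be the associated complex line bundle. The group $G$ acts on $L$ and covers the free action of $A$ on $T$ by translations. The center acts on the fibers of $L$ by a faithful character, whose first Chern class we denote by $v\in H^2(Z)$. We write $u_1,u_2\in H^2(G)$ for the first Chern classes of the characters $\chi_1=e^{2\pi ix/p}$ and $\chi_2=e^{2\pi iy/p}$.

The ruled surface $\mathbb P(L\oplus L^{-1})$ has sections of self-intersection $\pm 2p$. However $L\oplus L^{-1}$ is trivial as a smooth bundle. So for every $p$ this surface is $T^2\times S^2$, and the circle bundle $S(L\oplus L^{-1})$ over it is $T^2\times S^3$, with a free action of $G$. The dependence on $p$ survives in the equivariant Euler class of $L\oplus L^{-1}$, which up to sign is
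\begin{equation}\label{xi}
\xi=c_1^G(L)^2\in H^4_G(T).
\end{equation}

\subsection{Equivariant cohomology}

We work in the derived category of $\bbz G$-modules. We write $\bbz[-i]$ for the trivial module placed in cohomological degree $i$. For a complex $B$ and a subgroup $H\subset G$, the group $H^i(H;B)$ is the group of morphisms $\bbz[-i]\to B$ in the derived category of $\bbz H$-modules. If $Y$ is a $G$-space with singular cochain complex $C^*(Y)$, then $H^i(H;C^*(Y))=H^i_H(Y)$, and this is $H^i(Y/H)$ when $Y$ is a free $G$-CW complex. The constant functions give a morphism $\bbz\to C^*(Y)$, which we call the {\it unit}. Tensor products are derived tensor products over $\bbz$ with the diagonal action. Recall that $H^i(G)$ is a finite $p$-group for $i\neq 0$.

\subsection{Projective modules and finite complexes}

We need three facts about a finite $p$-group $G$.
\begin{enumerate}\itemsep=0pt
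\item[(F1)] Every action of $G$ on a free Abelian group of rank less than $p-1$ is trivial. This follows from the irreducibility of the cyclotomic polynomials.
\item[(F2)] Let $P$ be a finitely generated $\bbz G$-module that is free over $\bbz$. If $\mathrm{Tor}_1^{\bbz G}(\bbf_p,P)=0$, then $P/pP$ is free over the local ring $\bbf_pG$, and $P$ is projective \cite[Section VI.8]{Br82}.
\item[(F3)] Let $K$ be a connected CW complex of dimension at most $e$, where $e\geq3$, with fundamental group $G$. Suppose that the cellular chain complex of its universal cover is chain homotopy equivalent to a bounded complex $P_*$ of finitely generated projective modules, and that $\sum(-1)^i[P_i]=0$ in $\widetilde K_0(\bbz G)$. Then $K$ is homotopy equivalent to a finite complex of dimension at most $e$ \cite{Wa65, Wa66a}.
\end{enumerate}

\subsection{Subcritical Weinstein domains}\label{weinstein}

A Weinstein domain of dimension $2n$ is {\it subcritical} if its Morse function has only critical points of index less than $n$. Its boundary is a Stein fillable contact manifold. For $n>2$ we use the following two theorems \cite[Chapters 13 and 14]{CE12}.
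\begin{enumerate}\itemsep=0pt
\item[(W1)] Let $U$ be a compact $2n$-manifold with a nondegenerate $2$-form and a handle decomposition with all indices less than $n$. Then $U$ has a subcritical Weinstein structure whose symplectic form is homotopic to the given form through nondegenerate $2$-forms.
\item[(W2)] Two subcritical Weinstein structures on $U$ whose symplectic forms are homotopic through nondegenerate $2$-forms are Weinstein homotopic. By Gray's theorem they then induce isotopic contact structures on $\partial U$.
\end{enumerate}

\section{Free actions on complexes as contact actions}

In this section we show that free actions on different complexes of one homotopy type can be moved to a single contact manifold.

\subsection{Thickenings}

A {\it framing} of a manifold is a trivialization of its tangent bundle. The following lemma is a standard consequence of the theory in \cite{Ma63, Wa66b}. We include the proof because we need to keep track of framings.

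\begin{lemma}\label{thick}
Let $e\geq 2$ and $m\geq 2e+3$. Let $V,V'$ be compact simply connected framed $m$-manifolds that have handle decompositions with all indices at most $e$. If $V$ and $V'$ are homotopy equivalent, there is a diffeomorphism $V\to V'$ that matches the framings up to homotopy.
\end{lemma}

\begin{proof}
Cover a homotopy equivalence $V\to\operatorname{int}V'$ by the bundle isomorphism that matches the framings. Since $V$ has nonempty boundary, the Smale--Hirsch theorem deforms this bundle map to the differential of an immersion. As $2e<m$, a small perturbation makes the immersion injective on the union of the cores of the handles of $V$, and hence on a neighborhood of it. An isotopy shrinks $V$ into this neighborhood. So we may regard $V$ as a submanifold of $\operatorname{int}V'$, where the inclusion is a homotopy equivalence and matches the framings up to homotopy.

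Let $W=V'\setminus\operatorname{int}V$. Turning the handle decompositions upside down, we see that $V$ is built from $\partial V$, and $V'$ both from $\partial V'$ and from $W$, by adding handles of index at least $m-e\geq 3$. So $\partial V$, $\partial V'$ and $W$ are simply connected. By excision $H_*(W,\partial V)=H_*(V',V)=0$. The $h$-cobordism theorem now shows that $W$ is a collar, and the lemma follows.
\end{proof}

\begin{proposition}\label{transfer}
Let $K$ be a simply connected finite complex of dimension at most $e$, where $e\geq 2$, and let $n\geq e+2$. There is a closed Stein fillable contact manifold $(M,\cald)$ of dimension $2n-1$ with the following properties.
\begin{enumerate}\itemsep=0pt
\item[$1.$] If a finite group $G$ admits a finite free $G$-CW complex of dimension at most $e$ that is homotopy equivalent to $K$, then $G$ acts freely on $(M,\cald)$ by contactomorphisms.
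\item[$2.$] $\pi_i(M)\cong\pi_i(K)$ for $i\leq 2n-e-2$.
\item[$3.$] If $K$ is a closed stably parallelizable manifold, then $M$ is diffeomorphic to $K\times S^{2n-1-\dim K}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be a $G$-complex as in (1). The quotient $Y/G$ is homotopy equivalent to a finite simplicial complex of dimension at most $e$. Embed the latter in $\bbc^n$, and let $U$ be a smooth regular neighborhood. Then $U$ has a handle decomposition with indices at most $e<n$. By (W1) it has a subcritical Weinstein structure whose symplectic form is homotopic to the standard one.

The universal cover $V_Y$ of $U$ is a subcritical Weinstein domain that is homotopy equivalent to $K$. The group $G$ acts freely on $V_Y$ and preserves the Liouville form, so it acts freely on $\partial V_Y$ by contactomorphisms. Moreover $V_Y$ inherits a framing from $\bbc^n$, and its symplectic form is homotopic to the form that is standard in this framing.

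Apply the same construction to the trivial group and $Y=K$, and let $(M,\cald)$ be the contact boundary of $V_K$. Lemma \ref{thick} gives a diffeomorphism $V_Y\to V_K$ under which the two symplectic forms are homotopic through nondegenerate forms. By (W2), $\partial V_Y$ is contactomorphic to $(M,\cald)$. This proves (1).

Statement (2) holds because $V_K$ is built from $M$ by adding handles of index at least $2n-e$. For (3), apply Lemma \ref{thick} to $V_K$ and the parallelizable manifold $K\times D^{2n-\dim K}$.
\end{proof}

\subsection{Proof of Theorem \ref{universal}}

Let $G\subset\Diff(N)$ be finite, and let $P$ be the orthonormal frame bundle of a $G$-invariant metric. The diffeomorphism type of the compact manifold $P$ does not depend on the metric. Since $N$ is connected, an isometry that fixes a frame is the identity, so $G$ acts freely on $P$. Lift a triangulation of $P/G$ to $P$.

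Now use Milnor's construction \cite{Mi56}. The join of $k+2$ copies of $P$, with the diagonal action, is a finite free $G$-CW complex, and it is $k$-connected. Its dimension and its homotopy type are independent of $G$. Proposition \ref{transfer}, with $n$ large, gives the required contact manifold. \qed

\section{Heisenberg actions on products of spheres}

From now on $G=H_p$. By Proposition \ref{transfer} we need finite free $G$-complexes of bounded dimension that are homotopy equivalent to one product of spheres. Linear actions cannot supply them, since a complex representation of $G$ on which $Z$ acts nontrivially has dimension at least $p$.

\subsection{Euler classes and odd complexes}

\begin{definition}
An {\it odd complex} is a complex $B$ of $\bbz G$-modules with a morphism $\bbz\to B$, its {\it unit}, such that:
\begin{enumerate}\itemsep=0pt
\item[(i)] the unit induces an isomorphism onto $H^0(B)$;
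\item[(ii)] the other cohomology groups of $B$ lie in finitely many odd positive degrees, and are finitely generated free Abelian groups with trivial $G$-action.
\end{enumerate}
For $H\subset G$, a class in $H^*(H)$ {\it dies in $B$} if the unit sends it to zero in $H^*(H;B)$.
\end{definition}

The first step extracts an odd complex from the action on $T^2\times S^3$.

\begin{lemma}\label{seed}
There is an odd complex $B_1$ whose cohomology in positive degrees is $H^1(B_1)=\bbz^2$ and $H^3(B_1)=\bbz$, and in which $u_1,u_2\in H^2(G)$ and $v^2\in H^4(Z)$ die.
\end{lemma}

\begin{proof}
Let $\tau$ be the truncation of $C^*(T)$ to cohomological degrees at most one. Since $G$ acts on $T$ by translations, $\tau$ is an odd complex and there is an exact triangle $\tau\to C^*(T)\to\bbz[-2]$. For every $H\subset G$ we get an exact sequence, compatible with restriction,
\begin{equation}\label{les}
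H^{i-3}(H)\longrightarrow H^i(H;\tau)\longrightarrow H^i_H(T)\stackrel{\int}{\longrightarrow}H^{i-2}(H).
\end{equation}
The left hand group vanishes for $i=2$ and for $i=4$. So in these degrees $H^i(H;\tau)$ is a subgroup of $H^i_H(T)$.

The functions $e^{2\pi ix/p}$ and $e^{2\pi iy/p}$ on $T$ are nowhere vanishing equivariant sections of the line bundles defined by $\chi_1$ and $\chi_2$. Thus $u_1$ and $u_2$ vanish in $H^2_G(T)$, and so they die in $\tau$.

Next consider the class $\xi$ of (\ref{xi}). The subgroups $\langle a\rangle$ and $\langle b\rangle$ act freely on $T$ with $2$-dimensional quotient, so $\xi$ restricts to zero on both. Hence $\int\xi\in H^2(G)=\mathrm{Hom}(G,\mathbb Q/\bbz)$ vanishes on the generators $a$ and $b$, and is zero. By (\ref{les}), $\xi$ lies in $H^4(G;\tau)$. In other words it is a morphism $\xi\colon\bbz[-4]\to\tau$.

Let $B_1$ be the cone of this morphism, with the unit induced from $\tau$. It has the stated cohomology, and $u_1,u_2$ die in it. Finally $Z$ acts trivially on $T$, and in $H^*_Z(T)=H^*(BZ\times T)$ we have $c_1^Z(L)=v+c_1(L)$. Here $c_1(L)^2=0$, the class $c_1(L)$ is divisible by $p$, and $pv=0$. Therefore $\xi$ restricts to $v^2$ in $H^4_Z(T)$, and hence in $H^4(Z;\tau)$. Since $\xi$ maps to zero in $H^4(G;B_1)$, the class $v^2$ dies in $B_1$.
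\end{proof}

The group $H^1(B_1)$ is what remains of the torus. We remove it by taking a tensor power.

\begin{proposition}\label{power}
For every $k\geq1$ there is an odd complex $B_k$ in which $u_1^k$, $u_2^k$ and $v^{2k}$ die, and whose cohomology in positive degrees is given by
\[
\operatorname{rank}H^{2k+2i-1}(B_k)=\binom ki2^{k-i},\qquad i=0,\dots,k.
\]
\end{proposition}

\begin{proof}
Complete the unit of $B_1$ to an exact triangle $F\stackrel{\sigma}{\to}\bbz\to B_1$. The cohomology of $F$ is $\bbz^2$ in degree $2$ and $\bbz$ in degree $4$, with trivial action. Define $B_k$ to be the cone of $\sigma^{\otimes k}\colon F^{\otimes k}\to\bbz$. The K\"unneth formula shows that $B_k$ is an odd complex with the stated ranks.

A class $\gamma\colon\bbz[-j]\to\bbz$, defined over a subgroup $H$, dies in $B_1$ exactly when $\gamma=\sigma\circ f$ for some morphism $f\colon\bbz[-j]\to F$ over $H$. In that case $\gamma^k=\pm\sigma^{\otimes k}\circ f^{\otimes k}$, so $\gamma^k$ dies in $B_k$. Now apply Lemma \ref{seed}.
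\end{proof}

Fix $k\geq 2$ and put $r=3^k$. Let $2m_1-1\leq\dots\leq 2m_r-1$ be the degrees of a homogeneous basis of the positive degree cohomology of $B_k$. The integers $m_j$ are at least $k$ and do not depend on $p$.

\begin{lemma}\label{filter}
There are odd complexes $\bbz=B^{(0)},B^{(1)},\dots,B^{(r)}=B_k$ and exact triangles
\[
\bbz[-2m_j]\stackrel{e_j}{\longrightarrow}B^{(j-1)}\longrightarrow B^{(j)}
\]
whose second maps preserve units. The order of each $e_j\in H^{2m_j}(G;B^{(j-1)})$ is a power of $p$.
\end{lemma}

\begin{proof}
We descend from $j=r$. The top cohomology of $B^{(j)}$ lies in degree $t=2m_j-1$. Choose a surjection $H^t(B^{(j)})\to\bbz$, and let $B^{(j-1)}$ be the fiber of the resulting morphism $B^{(j)}\to\bbz[-t]$. The unit lifts to $B^{(j-1)}$ because $H^{-t}(G)=0$. Rotating the triangle gives $e_j$.

The complex $B^{(j-1)}$ is an iterated extension of $\bbz$ and of complexes $\bbz[-t']$ with $t'$ odd. So $H^{2m_j}(G;B^{(j-1)})$ is an iterated extension of subquotients of groups $H^i(G)$ with $i\neq0$. It is therefore a finite $p$-group.
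\end{proof}

\subsection{A tower of bundles}

We realize the classes $e_j$ as Euler classes. This is possible in any fixed range of dimensions once $p$ is large. We write $X^{(\nu)}$ for the $\nu$-skeleton of a CW complex $X$.

\begin{lemma}\label{bundle}
Given $m,\nu\geq 1$, the following holds for all sufficiently large primes $p$. Let $(X,Q)$ be a CW pair such that $H^i(X,Q;\pi)=0$ for all $i\leq\nu$ and all finite Abelian groups $\pi$ of order prime to $p$. Let $E$ be a complex vector bundle of rank $m$ on $Q$. Let $\gamma_i\in H^{2i}(X)$, for $1\leq i\leq m$, be classes that restrict to $c_i(E)$. Then $E$ extends to a bundle on $Q\cup X^{(\nu)}$ whose Chern classes are the restrictions of the $\gamma_i$.
\end{lemma}

\begin{proof}
The Chern classes define a map $BU(m)\to\prod_{i=1}^mK(\bbz,2i)$, which we turn into a fibration with fiber $\Phi$. It is a rational equivalence of simply connected spaces of finite type, and an isomorphism on $\pi_2$. So $\Phi$ is simply connected and its homotopy groups are finite. Take $p$ larger than the orders of $\pi_2(\Phi),\dots,\pi_{\nu}(\Phi)$.

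The classes $\gamma_i$ define a map from $X$ to the base of this fibration, and $E$ provides a lift over $Q$. The obstructions to extending the lift over the $\nu$-skeleton lie in the groups $H^i(X,Q;\pi_{i-1}(\Phi))$ with $i\leq\nu$. The coefficients are untwisted because the base is simply connected. So these groups vanish by hypothesis.
\end{proof}

To treat Theorems \ref{spheres} and \ref{lie} together, we let $\Sigma_m$ denote either $S^{2m-1}$ for all $m$, or $\SU(m)$ for all $m$. Put
\[
\Pi_j=\Sigma_{m_1}\times\dots\times\Sigma_{m_j},\qquad \Pi=\Pi_r,\qquad D=\dim\Pi .
\]
Each $\Pi_j$ is simply connected, has torsion free homology, and is independent of $p$.

\begin{example}\label{ktwo}
For $k=2$ the manifold $\Pi$ is either $(S^3)^4\times(S^5)^4\times S^7$, with $D=39$, or $\SU(2)^4\times \SU(3)^4\times \SU(4)$.
\end{example}

\begin{definition}
A {\it $\nu$-model} of a simply connected finite complex $Q$ is a finite connected CW complex $X$ with $\pi_1(X)=G$ that contains $Q$ as a subcomplex, such that the pair $(\tX,Q)$ is $\nu$-connected. Here $\tX$ is the universal cover, and $Q$ is identified with one of its lifts.
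\end{definition}

\begin{proposition}\label{tower}
Fix $n>D$. For all sufficiently large $p$ there is an $n$-model $X$ of $\Pi$ such that $u_1^k$ and $u_2^k$ vanish in $H^*(X)$, and $v^{2k}$ vanishes in $H^*(\tX/Z)$.
\end{proposition}

\begin{proof}
We construct inductively an $(n+r-j)$-model $X_j$ of $\Pi_j$ and a morphism $\phi_j\colon B^{(j)}\to C^*(\tX_j)$ that preserves units. Then $X=X_r$ has the required properties by Proposition \ref{power}.

For $X_0$ take the $(n+r+1)$-skeleton of a classifying space of $G$ with finite skeleta, and let $\phi_0$ be the unit. Suppose that $X_{j-1}$ and $\phi_{j-1}$ have been constructed. Write $\nu=n+r-j+1$, $m=m_j$ and $Q=\Pi_{j-1}$. By Lemma \ref{filter} the class
\[
\epsilon=\phi_{j-1}\circ e_j\in H^{2m}(G;C^*(\tX_{j-1}))=H^{2m}(X_{j-1})
\]
is torsion. So it restricts to zero on $Q$.

We check the hypothesis of Lemma \ref{bundle}. For $i<\nu$ the group $H_i(\tX_{j-1})\cong H_i(Q)$ is free, of rank independent of $p$. For large $p$ the group $G$ acts trivially on it, by (F1). If $\pi$ is finite of order prime to $p$, the transfer gives $H^*(X_{j-1};\pi)=H^*(\tX_{j-1};\pi)^G$. It follows that $H^i(X_{j-1};\pi)\to H^i(Q;\pi)$ is bijective for $i<\nu$ and injective for $i=\nu$. Hence $H^i(X_{j-1},Q;\pi)=0$ for $i\leq\nu$.

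Lemma \ref{bundle} now gives a bundle $E$ of rank $m$ on $X_{j-1}^{(\nu)}$ that is trivial on $Q$ and has Chern classes $(0,\dots,0,\epsilon)$. As $c_1(E)=0$, the structure group of $E$ reduces to $\SU(m)$. The reduction is trivial on $Q$ because $H^1(Q)=0$. Let $X_j$ be the total space of the associated bundle with fiber $\Sigma_m$.

The space $X_j$ contains $Q\times\Sigma_m=\Pi_j$, and it has fundamental group $G$ because $m\geq2$. The relative homotopy groups of $(\tX_j,\Pi_j)$ are those of $(\tX_{j-1}^{(\nu)},Q)$. So, after replacing $(X_j,\Pi_j)$ by a homotopy equivalent finite CW pair, we have a $(\nu-1)$-model of $\Pi_j$.

The pullback of $E$ to $X_j$ has a nowhere vanishing section, so $\epsilon$ pulls back to zero. This says that the composite $B^{(j-1)}\to C^*(\tX_{j-1})\to C^*(\tX_j)$ vanishes on $e_j$. It therefore extends to the cone $B^{(j)}$, and this defines $\phi_j$. Only finitely many lower bounds on $p$ have been imposed, which completes the proof.
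\end{proof}

\subsection{Reduction to a finite complex}

The cover $\tX$ agrees with $\Pi$ only up to degree $n$, and its homology above that degree is not bounded in terms of $k$. The vanishing of the three classes in Proposition \ref{tower} allows us to cut this part away.

\begin{lemma}\label{gap}
If $X$ is as in Proposition \ref{tower}, then $H^i(X;\bbf_p)=0$ for $D+8k\leq i\leq n$.
\end{lemma}

\begin{proof}
All cohomology in this proof has coefficients in $\bbf_p$. Since $(\tX,\Pi)$ is $n$-connected, $H^i(\tX)=0$ for $D<i\leq n$.

Let $Z$ act freely on $S=S^{4k-1}\subset\bbc^{2k}$ through its character with Chern class $v$. The sphere bundle $(\tX\times S)/Z\to\tX/Z$ has Euler class $\pm v^{2k}=0$. By the Gysin sequence, $H^*(\tX/Z)$ injects into the cohomology of the total space. That space also fibers over the $(4k-1)$-manifold $S/Z$, with fiber $\tX$. The Serre spectral sequence then gives $H^i(\tX/Z)=0$ for $D+4k\leq i\leq n$.

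Next let $A$ act freely on $S'=S^{2k-1}\times S^{2k-1}$ through $\chi_1$ and $\chi_2$. The projection $(\tX\times S')/G\to X$ is an iterated sphere bundle with Euler classes $\pm u_1^k=0$ and $\pm u_2^k=0$. So it is injective on cohomology. Its total space also fibers over the $(4k-2)$-manifold $S'/A$, with fiber $\tX/Z$. A second application of the Serre spectral sequence gives the result.
\end{proof}

\begin{proposition}\label{finite}
For all sufficiently large $p$ there is a finite free $H_p$-CW complex of dimension at most $D+10k$ that is homotopy equivalent to $\Pi\times S^{2k-1}$.
\end{proposition}

\begin{proof}
Put $d=D+8k$ and let $X$ be given by Proposition \ref{tower} with $n=d+3$. Let $C_*$ be the cellular chain complex of $\tX$, and let $P=\ker(C_d\to C_{d-1})$. The homology of $\tX$ vanishes in degrees $d$, $d+1$ and $d+2$. So
\[
C_{d+3}\longrightarrow C_{d+2}\longrightarrow C_{d+1}\longrightarrow P\longrightarrow 0
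\]
is the beginning of a free resolution of $P$. Hence $\mathrm{Tor}_1^{\bbz G}(\bbf_p,P)=H_{d+2}(X;\bbf_p)$, which is zero by Lemma \ref{gap}. By (F2) the module $P$ is projective.

The complex $\tX^{(d)}$ contains $\Pi$. It has the homology of $\Pi$ in degrees below $d$, and its homology in degree $d$ is $P$. The Hurewicz map $\pi_d(\tX^{(d)})\to P$ is onto, because $P$ is generated by the boundaries of the $(d+1)$-cells of $\tX$. As $P$ is projective, this map has a $\bbz G$-linear section.

Wedge countably many $d$-spheres onto $X^{(d)}$. In the universal cover, the homology in degree $d$ becomes $P\oplus R$ with $R$ free of countable rank. This module is free by the Eilenberg swindle, and the Hurewicz map still has a section. Attach $(d+1)$-cells along the images of a basis under this section, and call the result $K$. Then $\pi_1(K)=G$ and $\dim K=d+1$. The inclusion $\Pi\to\widetilde K$ is a homology isomorphism of simply connected complexes, hence a homotopy equivalence.

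The chain complex of $\widetilde K$ is the direct sum of a contractible complex and
\[
P_*=(P\to C_d\to\dots\to C_0).
\]
So the chain complex of $\widetilde K\times S^{2k-1}$ is equivalent to the sum of $P_*$ and a shift of $P_*$ by an odd degree. Its class in $\widetilde K_0(\bbz G)$ is therefore zero. By (F3), $K\times S^{2k-1}$ is homotopy equivalent to a finite complex of dimension at most $d+2k$. The universal cover of that complex is the one we want.
\end{proof}

\subsection{Proof of Theorem \ref{spheres}}

Take $\Sigma_m=S^{2m-1}$, and suppose that Proposition \ref{finite} holds for all $p>p_0$. For a prime $q\leq p_0$, let $\rho$ be a $q$-dimensional unitary representation of $H_q$ in which the center acts by a faithful character. Then $H_q$ acts freely on the product of unit spheres
\[
\Pi(q)=S(\chi_1^{\oplus k})\times S(\chi_2^{\oplus k})\times S(\rho^{\oplus k}).
\]
Indeed a noncentral element has no fixed point on one of the first two factors, and a nontrivial central element has none on the third. Put
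\[
K=\Pi\times S^{2k-1}\times\prod_{q\leq p_0}\Pi(q).
\]
For any prime $p$, let $H_p$ act on $\Pi(p)$ if $p\leq p_0$, and on the complex of Proposition \ref{finite} if $p>p_0$. Let it act trivially on the remaining factors. This gives a finite free $H_p$-CW complex homotopy equivalent to $K$, whose dimension is bounded independently of $p$.

The manifold $K$ is stably parallelizable. So Proposition \ref{transfer}, with $n$ large, gives a Stein fillable contact structure on $M=K\times S^{2n-1-\dim K}$ that admits a free contact action of every $H_p$. All the sphere factors of $M$ have dimension at least $2k-1$.

Finally let $k=2$ and omit the primes $q\leq p_0$. By Example \ref{ktwo}, $K=(S^3)^5\times(S^5)^4\times S^7$ has dimension $42$. In Proposition \ref{transfer} we can take $e=D+10k=59$ and $n=61$. The last sphere then has dimension $121-42=79$. \qed

\subsection{Actions on compact Lie groups}

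\begin{proof}[Proof of Theorem \ref{lie}]
Take $\Sigma_m=\SU(m)$ and $k=2$. Then $\Lambda=\Pi\times S^3=\SU(2)^5\times\SU(3)^4\times\SU(4)$ is a parallelizable manifold of even dimension. By Propositions \ref{finite} and \ref{transfer} there is an $l\geq3$ such that, for all large $p$, the group $G=H_p$ acts smoothly and freely on $M=\Lambda\times S^{2l-1}$. It remains to replace the sphere by $\SU(l)$.

Consider the principal $\SU(l-1)$-bundle $\Lambda\times\SU(l)\to M$, and let $E$ be the associated vector bundle of rank $l-1$. It is pulled back from $S^{2l-1}$, so its Chern classes vanish. Let $X$ be the mapping cylinder of $M\to M/G$. For large $p$, (F1) shows that $G$ acts trivially on the torsion free homology of $M$. By the transfer, $H^*(X,M;\pi)=0$ for every finite Abelian group $\pi$ of order prime to $p$.

By Lemma \ref{bundle} with $\nu=\dim M+1$, the bundle $E$ is the pullback of a bundle on $M/G$ with vanishing Chern classes, which we may take to be smooth. Reduce the structure group of that bundle to $\SU(l-1)$. Since $H^1(M)=0$, the pullback of the resulting principal bundle to $M$ is isomorphic to $\Lambda\times\SU(l)\to M$. The group $G$ acts freely on this pullback. Thus $H_p$ acts smoothly and freely on $\Lambda\times\SU(l)$ for all large $p$.

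For each of the finitely many remaining primes $q$, add a factor $\SU(q+1)$. It contains $H_q$, which acts on it freely by translations.
\end{proof}

We have made no attempt to minimize dimensions. By the results recalled in the introduction, a simply connected closed manifold whose diffeomorphism group is not Jordan has dimension at least five, and the least such dimension is not determined here. In particular, our method does not decide whether $\Diff(S^2\times S^3)$ is Jordan. We also do not know whether the contact structure in Theorem \ref{spheres} can be taken to be of Sasaki type.

\end{document}
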